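\documentclass{article}
\usepackage{amssymb,amsmath,amscd,amsthm}
\usepackage[a4paper,hscale=0.78,vscale=0.8]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label={\alph*})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ra}{\R_{\mathrm{alg}}}
\newcommand{\Rt}{\R_{\mathrm{tr}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ori}{or}
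\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}

\title{Topological group cohomology and Hilbert's third problem\\ for algebraic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the rational scissors congruence groups of Euclidean, spherical and hyperbolic polytopes with algebraic vertices in all dimensions. The method is to compare the homology of the isometry groups with the topological group cohomology of Lie groups. This solves the generalised third problem of Hilbert for algebraic Euclidean polytopes: they are classified by volume and Dehn invariants. For lattice polytopes, Hadwiger's invariants, which use only dihedral angles, already suffice. For general polytopes we show that they fail to do so in every dimension $n\geq5$. In the spherical and hyperbolic case the Dehn complexes of algebraic polytopes have the cohomology predicted by Goncharov.
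\end{abstract}

\tableofcontents

\section*{Introduction}

A Lie group $G$ carries two kinds of cohomology. The topological group cohomology $H^*(G;A)$ is computable. For semi-simple $G$ it is governed by the compact dual $G_u/K$ and its Chern--Weil homomorphism, as worked out by Wockel \cite{Wo}. The cohomology of the underlying abstract group contains all characteristic classes of flat bundles, and it is unknown even for $\SO_3$. One wants to know how much of the second theory is seen by the first.

This question has a classical geometric form. Two polytopes are \emph{scissors congruent} if one can be cut into finitely many polytopes and reassembled, using isometries, into the other. Scissors congruence classes are homology classes of the abstract isometry group \cite{Du82}, and the volume comes from a class in its topological group cohomology. On the sphere, for instance, this is the Cheeger--Simons class attached to the Euler class \cite{CS}. Hilbert's third problem, in its generalised form \cite{Sah,Du01}, asks whether the volume and the Dehn invariants determine a polytope up to scissors congruence.

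For a convex polytope $P\subseteq\R^n$ the \emph{Dehn invariants} are the sums over faces
\begin{equation}\label{eq:Dehn}
D_k(P)=\sum_{\dim f=n-k}\vol(f)\otimes\angle(f,P)\in\R\otimes_\Q\cS_k(\R),\qquad 0\leq k<n.
\end{equation}
Here the solid angle $\angle(f,P)$ is a polytope in $S^{k-1}$, and $\cS_k(\R)$ is the rational scissors congruence group of such polytopes modulo suspensions. Thus $D_0$ is the volume and $D_2$ is Dehn's original invariant. Hadwiger \cite{Ha54} had earlier introduced the more elementary invariants
\begin{equation}\label{eq:Hadwiger}
h_j(P)=\sum_{\substack{P=f_0\supset\dots\supset f_j\\ \dim f_i=n-2i}}\vol(f_j)\otimes\angle(f_j,f_{j-1})\otimes\dots\otimes\angle(f_1,f_0)\in\R\otimes_\Q(\R/\pi\Q)^{\otimes j},\qquad 0\leq 2j<n.
\end{equation}
Both families extend additively to all polytopes. They coincide for $n\leq4$, and they are complete for $n=3$ by Sydler \cite{Sy} and for $n=4$ by Jessen \cite{Je}. To our knowledge, completeness has not been decided for either family in any dimension $n\geq5$, even for lattice polytopes. Our main result is the following.

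\begin{thmA}
Let $P,Q\subseteq\R^n$ be polytopes, where $n\geq1$ is arbitrary.
\begin{enumerate}
\item If the vertices have algebraic coordinates, then $P$ and $Q$ are scissors congruent if and only if $D_k(P)=D_k(Q)$ for all $0\leq k<n$.
\item If the coordinates are totally real algebraic numbers, for instance integers, then $P$ and $Q$ are scissors congruent if and only if $h_j(P)=h_j(Q)$ for all $0\leq2j<n$.
\item For every $n\geq5$ there is a polytope with algebraic vertices that has the same invariants $h_j$ as a cube, but is not scissors congruent to a cube.
\end{enumerate}
\end{thmA}

We also determine the groups in which the Dehn invariants take their values, and their hyperbolic counterparts. We write $K_j(\Qb)^{\pm}$ for the eigenspaces of complex conjugation on $K_j(\Qb)\otimes\Q$.

\begin{thmB}
Consider the rational scissors congruence groups of polytopes with algebraic vertices, taken modulo suspensions in the spherical case. In every dimension the spherical and the hyperbolic Dehn complex are exact, except at their first term. There the cohomology, which is the joint kernel of the Dehn invariants, is
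\[
K_{2m-1}(\Qb)^{(-1)^m}\ \text{for }S^{2m-1},\qquad K_{2m-1}(\Qb)^{(-1)^{m-1}}\ \text{for }H^{2m-1},\qquad 0\ \text{for }S^{2m},\qquad \Q\ \text{for }H^{2m}.
\]
\end{thmB}

Goncharov \cite{Go} conjectured that the Dehn complexes in dimension $2m-1$ compute the weight $m$ part of algebraic $K$-theory. For $\Qb$ this part is concentrated in degree $2m-1$, so Theorem~B gives the predicted answer for algebraic polytopes.

\medskip

The sections are organised as follows. Section~\ref{sec:recap} fixes the notation for scissors congruence groups. In Section~\ref{sec:flags} we resolve the module of polytopes by flags and read off the Dehn invariants from the resolution. Section~\ref{sec:cohomology} computes the relevant homology of the isometry groups through compact dual symmetric spaces. The outcome is that in dimension $n$ it starts in degree $n$ and has a gap in degree $n+1$. In Section~\ref{sec:structure} we show that this gap determines the scissors congruence groups, which proves Theorem~B. Theorem~A is proved in Section~\ref{sec:euclid}. Section~\ref{sec:examples} contains examples and applications: algebraic polytopes that tile space are scissors congruent to cubes, and scissors congruence of algebraic polytopes in $\R^n$ is decidable.

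\medskip

The tools that we use are known. The description of polytopes by flags and the use of Lusztig-type resolutions are due to Dupont \cite{Du82,Du01}. The relation between Dehn complexes and the homology of orthogonal groups was developed by Cathelineau \cite{Ca} and by Campbell and Zakharevich \cite{CZ}. The map to $K$-theory by half-spin representations is Goncharov's \cite{Go}. In dimension three, Theorem~B follows from the work of Dupont, Parry and Sah and from Borel's computation of $K$-groups \cite{DPS,Du01,Bo}. The arithmetic input is the comparison theorem of Borel and of Borel and Yang \cite{BW,BY}. Related recent work on general linear groups over number fields is that of Kupers, Rudenko and Sierra \cite{KRS}. What we add is that the comparison theorem, applied to spin groups with trivial and with non-trivial coefficients, makes the flag resolution degenerate in all dimensions at once.

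We do not settle Hilbert's problem for polytopes whose faces have transcendental directions. The comparison theorem is false over $\R$, where $H_1(\SO_3(\R);\R^3)\cong\Omega^1_{\R/\Q}$ \cite{DS}. In the spherical and hyperbolic case we also leave open the torsion, and the transcendence question of whether the volume alone is injective on the groups in Theorem~B.

\section{A recap of scissors congruence}\label{sec:recap}

General references for this section are \cite{Sah,Du01}. Tensor products are over $\Q$. Homology of groups is that of abstract groups, with rational coefficients unless others are shown.

A field is \emph{Pythagorean} if every sum of squares in it is a square. Examples are the field $\Ra$ of real algebraic numbers and its subfield $\Rt$ of totally real numbers. In this section and the next, $F$ is $\R$ or a Pythagorean subfield of $\Ra$. Whenever we consider hyperbolic geometry, $F$ is $\R$ or $\Ra$.

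We realise $X^n=E^n,S^n,H^n$ in $\R^{n+1}$ as the hyperplane $x_0=1$, the unit sphere and the upper sheet of the standard hyperboloid. Put $W=F^{n+1}$. Let $G_n\leq\GL(W)$ be the group of isometries of $X^n$ with entries in $F$, and let $\Q^t$ be the $G_n$-module given by the determinant.

A \emph{$p$-flat} is a linear subspace $U\subseteq W$ of dimension $p+1$ that is spanned by points of $X^n$. Our assumptions on $F$ allow Gram--Schmidt orthonormalisation. Hence every subspace containing a flat is a flat, $W/U$ is a Euclidean vector space isometric to $F^{n-p}$, and $G_n$ acts transitively on the $p$-flats with stabiliser $G_p\times\Or_{n-p}(F)$.

\begin{definition}
Let $\St_\R(X^n)$ be the $\Q$-span of the indicator functions of geodesic $n$-simplices in $X^n$, modulo null sets. For $X=S$ we also divide by the \emph{suspensions}, that is, by the convex polytopes containing a pair of antipodal points. Let $\St(X^n)\subseteq\St_\R(X^n)$ be the span of the simplices with vertices in $W$, and put
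\[
\cP_F(X^n):=H_0(G_n;\St(X^n)).
\]
For a Euclidean vector space $V\cong F^k$ we write $\St(V)$ for the module of its unit sphere, with $\St(0)=\Q$. We put $\cS_k=\cS_k(F):=H_0(\Or_k(F);\St(F^k))$. Thus $\cS_0=\Q$ and $\cS_k=\cP_F(S^{k-1})$ for $k\geq1$.
\end{definition}

\begin{remark}\label{rem:Zylev}
The integral scissors congruence group of $E^n$, $n\geq1$, is a real vector space. Moreover, polytopes with the same class in it are scissors congruent, by Zylev's cancellation theorem (see \cite{Sah,Du01} for both facts). So two polytopes in $\R^n$ are scissors congruent if and only if they have the same class in $\cP_\R(E^n)$.
\end{remark}

\begin{remark}\label{rem:S2}
Arc length identifies $\cS_2(\R)$ with $\R/\pi\Q$. Since $\SO_2(F)$ is transitive on unit vectors, the map sending a rotation $g$ to the arc from $x$ to $gx$ is a surjection $\SO_2(F)\otimes_{\mathbb Z}\Q\to\cS_2(F)$. Its composite with the map to $\R/\pi\Q$ is injective. Hence $\cS_2(F)$ embeds into $\R/\pi\Q$.
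\end{remark}

\begin{lemma}\label{lem:Tarski}
The map $\cP_{\Ra}(X^n)\to\cP_\R(X^n)$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\sum a_i[\sigma_i]$ vanishes in $\cP_\R(X^n)$, where the $\sigma_i$ are algebraic simplices. Then there are rational numbers $b_j,c_l$, simplices $\tau_j$, isometries $g_j$ and, in the spherical case, suspensions $\lambda_l$ such that
\[
\sum a_i1_{\sigma_i}=\sum b_j(1_{\tau_j}-1_{g_j\tau_j})+\sum c_l1_{\lambda_l}
\]
away from the boundaries of these sets. Fix the coefficients and the number of inequalities defining each $\lambda_l$. The existence of $\tau_j,g_j,\lambda_l$ is then a first-order statement about ordered fields with parameters in $\Ra$. By the Tarski--Seidenberg principle it holds over $\Ra$.
\end{proof}

\section{The flag resolution and the Dehn invariants}\label{sec:flags}

Let $C(X^n)$ be the chain complex spanned in degree $s$ by the chains of flats $U_0\subsetneq\dots\subsetneq U_s=W$. Its boundary is the alternating sum of the omissions of $U_0,\dots,U_{s-1}$. Linearly independent points $x_0,\dots,x_n\in X^n\cap W$ give rise to the \emph{apartment}
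\[
[x_0,\dots,x_n]:=\sum_{\pi}\operatorname{sgn}(\pi)\,\big(\langle x_{\pi0}\rangle\subset\langle x_{\pi0},x_{\pi1}\rangle\subset\dots\subset W\big),
\]
which is a cycle of top degree. For an $F$-vector space $U$, let $\ori(U)$ be the rational line spanned by its two orientations, with opposite orientations summing to zero. Then $\ori(W)=\ori(U)\otimes\ori(W/U)$ for $U\subseteq W$.

\begin{lemma}\label{lem:Tits}
The homology of $C(X^n)$ is concentrated in degree $n$. There is an isomorphism of $G_n$-modules
\[
\St(X^n)\cong H_n(C(X^n))\otimes\ori(W)
\]
that sends the simplex with vertices $x_0,\dots,x_n$ to $[x_0,\dots,x_n]$ tensored with the orientation of this basis.
\end{lemma}

\begin{proof}
We recall the Solomon--Tits argument. Up to a shift by one, $C(X^n)$ is the reduced chain complex of the poset of proper flats. Let $n\geq1$ and fix a point $x$. Removing the hyperplanes that miss $x$ leaves a poset which is contractible via $U\subseteq U+\langle x\rangle\supseteq\langle x\rangle$. Collapsing this subposet gives the wedge of the suspensions of the posets belonging to the removed hyperplanes. By induction, the homology lies in degree $n$ and is spanned by apartments.

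For $F=\R$ the isomorphism is Dupont's, see \cite{Du82} or \cite[Chapters 2 and 3]{Du01}. The top cycles over $F$ form a subspace of the top cycles over $\R$, spanned by the apartments over $F$. So the isomorphism restricts as claimed.
\end{proof}

From now on we regard $\St(X^n)$ as the space of those combinations of complete flags $U_0\subset\dots\subset U_n=W$ that are annihilated by the omission of $U_i$ for each $i<n$, twisted by $\ori(W)$. In particular $-1$ acts on $\St(F^k)$ by $(-1)^k$, so that $\cS_k=0$ for odd $k$.

\begin{remark}\label{rem:Dehn}
Let $p+k=n$. Cutting each flag at its member $U_p$ defines a $G_n$-map
\begin{equation}\label{eq:cut}
\St(X^n)\to\bigoplus_{U\text{ a $p$-flat}}\St(U)\otimes\St(W/U),
\end{equation}
where $\St(U)$ is the module of the geometry $X^p$ inside $U$. By the formula for apartments, it sends a simplex $\sigma$ to $\sum_f f\otimes\angle(f,\sigma)$. Here $f$ runs through the $p$-faces, and $\angle(f,\sigma)$ is the interior angle, spanned by the images of the remaining vertices. On coinvariants we get the Dehn invariant
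\[
\Delta_k\colon\cP_F(X^n)\to\cP_F(X^{n-k})\otimes\cS_k.
\]
Two cuts of a flag commute. Hence $\cS=\bigoplus_k\cS_k$ is a graded coalgebra and $\cP_F(X)=\bigoplus_n\cP_F(X^n)$ is a graded right comodule. In the Euclidean case we divide out the subcomodule $\cP_F(E^0)$, so we only use $n\geq1$ and $k<n$. The invariant \eqref{eq:Dehn} is $D_k=(\vol\otimes\id)\Delta_k$. The \emph{Dehn complex} is the cobar complex
\[
\cP_F(X^n)\to\bigoplus_{k>0}\cP_F(X^{n-k})\otimes\cS_k\to\bigoplus_{k,l>0}\cP_F(X^{n-k-l})\otimes\cS_l\otimes\cS_k\to\cdots.
\]
\end{remark}

For $0\leq p\leq n$, let $L^p=L^p(X^n)$ be the space of combinations of flags $U_p\subset U_{p+1}\subset\dots\subset U_n=W$, with $U_i$ an $i$-flat, that are annihilated by the omission of $U_i$ for each $p<i<n$. We again twist by $\ori(W)$. Then
\begin{equation}\label{eq:Lp}
L^p=\bigoplus_{U\text{ a $p$-flat}}\ori(U)\otimes\St(W/U),
\end{equation}
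and omitting the first member defines a map $L^p\to L^{p+1}$.

\begin{proposition}\label{prop:resolution}
\begin{enumerate}
\item The sequence $0\to\St(X^n)\to L^0\to L^1\to\dots\to L^n\to0$ is exact, and $L^n\cong\Q^t$.
\item Fix $p$ and put $N^\bullet=\bigoplus_U L^\bullet(U)\otimes\St(W/U)$, where $U$ runs through the $p$-flats. Then \eqref{eq:cut} extends to a $G_n$-map of resolutions $c\colon L^\bullet\to N^\bullet$. It is the identity in degree $p$, and $N^j=0$ for $j>p$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Filter $C(X^n)$ by the subcomplexes spanned by the chains whose first member is a flat of dimension at least $p$. For $p<n$, the $p$-th quotient is the sum, over the $p$-flats $U$, of the complexes of the unit spheres of $W/U$, shifted by one. By Lemma~\ref{lem:Tits} its homology is concentrated in degree $n-p$, and after the twist it equals $L^p$. The same is clear for $p=n$. The connecting maps omit the first member. So $L^\bullet$ computes the twisted homology of $C(X^n)$, and Lemma~\ref{lem:Tits} gives the claim.

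b) For $j\leq p$, the space $N^j$ has the same description by flags as $L^j$, except that no condition is imposed at $i=p$. Let $c$ be the inclusion for $j\leq p$ and zero for $j>p$. It commutes with the differentials.
\end{proof}

\section{The relation to topological group cohomology}\label{sec:cohomology}

From now on $F\subseteq\Ra$. By \eqref{eq:Lp}, the homology of $G_n$ with coefficients in $L^\bullet$ is built from the following groups.

\begin{definition}
For $X=S,H$ put $A_{n,j}(X):=H_{n+j}(G_n;\Q^t)$. For $X=E$ put
\[
A_{n,j}(E):=\ker\big(H_{n+j}(G_n;\Q^t)\to H_{n+j}(\Or_n(F);\Q^t)\big),
\]
where the map is the split surjection induced by taking linear parts. We abbreviate $A_n:=A_{n,0}$.
\end{definition}

The purpose of this section is to prove the following theorem. Superscripts on $K$-groups denote eigenspaces of complex conjugation on rational $K$-theory.

\begin{theorem}\label{thm:gap}
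In all three geometries, $A_{n,j}=0$ for $j<0$ and for $j=1$. Moreover,
\begin{align*}
A_{2m-1}(S)&\cong K_{2m-1}(F(i))^{(-1)^m}, & A_{2m}(S)&=0,\\
A_{2m-1}(H)&\cong K_{2m-1}(\Qb)^{(-1)^{m-1}}, & A_{2m}(H)&\cong\Q,
\end{align*}
and $A_0(E)=0$. For $n\geq1$ the translation subgroup induces a surjection $\Lambda^n_\Q F^n\to A_n(E)$ with the same kernel as $\det\colon\Lambda^n_\Q F^n\to F$.
\end{theorem}

We write $H^*(G;M)$ for topological group cohomology, which for vector space coefficients is continuous cohomology. The link to abstract groups is the following known result.

\begin{theorem}[Borel, Borel--Yang]\label{thm:BY}
Let $\bG$ be a simply connected semi-simple group over a number field $k$, and let $G_\infty=\bG(k\otimes\R)$.
\begin{enumerate}
\item Restriction is an isomorphism from $H^*(G_\infty;\R)$ to the real cohomology of the abstract group $\bG(k)$.
\item If $\bG$ is anisotropic over $k$ and $M$ is a non-trivial irreducible finite-dimensional complex representation of $G_\infty$, then $H_*(\bG(k);M)=0$.
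\end{enumerate}
\end{theorem}

By restriction of scalars and the K\"unneth formula it suffices to treat absolutely almost simple groups. Then a) is \cite[Theorem 2.1]{BY}, which rests on \cite{BFG}, and b) is contained in \cite[Chapter XIII]{BW}.

\begin{remark}
Since b) is the key to the Euclidean case, we recall its proof. For a finite set $\Sigma$ of finite places, the group $\Gamma_\Sigma$ of $\Sigma$-integral points is a cocompact lattice in $G_\infty\times\prod_{v\in\Sigma}\bG(k_v)$. By Matsushima's formula \cite[Chapter XIII]{BW}, $H^*(\Gamma_\Sigma;M^*)$ is the sum of the spaces
\[
H^*(G_\infty;\pi_\infty\otimes M^*)\otimes_\C\bigotimes_{v\in\Sigma}H^*(\bG(k_v);\pi_v),
\]
where $\pi$ runs through the irreducible constituents of the $L^2$-space of the quotient. The trivial representation contributes nothing, because the Casimir element acts on $M^*$ by a non-zero scalar. For any other $\pi$, strong approximation shows that $\pi_v$ has no invariant vectors whenever $\bG(k_v)$ is non-compact. So $H_d(\Gamma_\Sigma;M)=0$ as soon as $\Sigma$ contains more than $d$ such places. Almost all places are of this kind, and $\bG(k)$ is the union of the $\Gamma_\Sigma$.
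\end{remark}

Let $X=S$ or $X=H$, and let $q=\pm x_0^2+x_1^2+\dots+x_n^2$ be the corresponding form. Let $r$ be the reflection in the last coordinate. For $n\geq2$, the group $\Spin_q(F)$ maps with kernel $\pm1$ onto the subgroup of $G_n$ of determinant one. Indeed, $G_n$ is generated by reflections in vectors with $q=1$. Therefore
\begin{equation}\label{eq:colim}
H_*(G_n;\Q^t)=\varinjlim_{k\subseteq F}H_*(\Spin_q(k))^-,
\end{equation}
where $k$ runs through number fields and the minus sign denotes the $(-1)$-eigenspace of $r$.

\begin{remark}\label{rem:duals}
Let $n\geq2$ and $\bG=\Spin_q$. The algebra $H^*(G_\infty;\R)$ is the cohomology of the compact dual symmetric space (see \cite[Sections 3--5]{Wo} or \cite{BW}). This space is a product with one factor for each infinite place $v$ of $k$.
\begin{enumerate}
\item If $v$ is real and $X=S$, the factor is a point.
\item If $v$ is real and $X=H$, the factor is $S^n$. Its top class $e_v$ is negated by $r$.
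\item If $v$ is complex, the factor is the compact group $\Spin(n+1)$. Its cohomology is an exterior algebra. The generators that are suspensions of Pontryagin classes have degrees $3,7,\dots$ and are fixed by $r$. For odd $n$ there is one more generator $e_v$, the suspension of the Euler class. It has degree $n$ and is negated by $r$.
\end{enumerate}
So the $(-1)$-eigenspace is spanned by the monomials with an odd number of factors $e_v$. In degree $n$ it has the $e_v$ as a basis. All other such monomials have degree at least $\min(n+3,3n)>n+1$. We also see that $H^1(G_\infty;\R)=0$.
\end{remark}

\begin{lemma}\label{lem:K}
Let $n=2m-1\geq3$, let $k\subseteq F$ be a number field, and put $\delta=(-1)^m\det q$. There is an isomorphism
\[
\kappa\colon H_n(\Spin_q(k))^-\to K_n(k(i))^{\delta},
\]
compatible with inclusions of fields.
\end{lemma}

\begin{proof}
The form $q$ splits over $\Q(i)$, so the half-spin representations $S^\pm$ are defined over this field. We view $K_n(k(i))\otimes\Q$ as the space of indecomposables in $H_n(\SL(k(i)))$ and put $\kappa=S^+_*-S^-_*$. The volume element of the Clifford algebra has square $\delta$ and acts on $S^\pm$ by $\pm\sqrt\delta$. So conjugation preserves both representations if $\delta=1$ and exchanges them if $\delta=-1$. Thus $\kappa$ lands in the $\delta$-eigenspace.

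Let $b$ be the Borel class of $\SL(\C)$ in degree $n$. It is primitive, and on the compact dual $\SU$ it is a non-zero multiple of the suspension of $\operatorname{ch}_m$. In terms of Chern roots we have
\[
\operatorname{ch}(S^+)-\operatorname{ch}(S^-)=\pm\prod_{j=1}^m(e^{y_j/2}-e^{-y_j/2}),
\]
and the term of degree $2m$ is the Euler class, up to sign. So on $\Spin_q(\C)$ the class $(S^+)^*b-(S^-)^*b$ is a non-zero multiple of the generator $e$ from Remark~\ref{rem:duals}~c).

This generator restricts non-trivially to $\Spin(n,1)$. Indeed, on compact duals the inclusion becomes the Cartan map
\[
S^n=\Spin(n+1)/\Spin(n)\to\Spin(n+1),\qquad g\mapsto g\,\theta(g)^{-1},
\]
where $\theta$ is conjugation by a reflection. The pull-back of the primitive class $e$ to $\Spin(n+1)$ along this map is $e-\theta^*e=2e\neq0$.

It follows that each functional $e_v$ on $H_n(\Spin_q(k))^-$ factors through $\kappa$: up to a scalar, it is $\kappa$ followed by $b$ at an embedding $k(i)\to\C$ over $v$. By Theorem~\ref{thm:BY}~a) and Remark~\ref{rem:duals}, $\kappa$ is injective.

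Let $k$ have $r_1$ real and $r_2$ complex places. The source of $\kappa$ has dimension $r_2$ for $X=S$ and $r_1+r_2$ for $X=H$. By Borel's theorem \cite{Bo}, $K_n(k(i))\otimes\Q$ has dimension $r_1+2r_2$. Its invariant part $K_n(k)\otimes\Q$ has dimension $r_2$ for even $m$ and $r_1+r_2$ for odd $m$. So the $(-1)^m$-eigenspace has dimension $r_2$ and the other eigenspace has dimension $r_1+r_2$. Hence $\kappa$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We begin with $X=S,H$. The group $G_0$ is $\{\pm1\}$ for $X=S$ and trivial for $X=H$, which settles $n=0$. For $n=1$, the subgroup $T$ of determinant one is the group of elements of norm one in $F(i)^\times$, respectively $F_{>0}$. The reflection acts on it by inversion. So $H_*(G_1;\Q^t)$ is the odd part of $\Lambda^*(T\otimes_{\mathbb Z}\Q)$, which gives the claim.

For $n\geq2$, the vanishing statements, including $A_{2m}(S)=0$, follow from \eqref{eq:colim}, Theorem~\ref{thm:BY}~a) and Remark~\ref{rem:duals}. Lemma~\ref{lem:K} gives $A_{2m-1}$.

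Let $X=H$ and let $n\geq2$ be even. Then the classes $e_v$ are indexed by the real places. For $k\subseteq k'$, the class $e_{v'}$ restricts to $e_v$ if $v'$ lies over $v$. Choose $a\in k$ positive at the given embedding $v_0\colon k\to\R$ and negative at all other real places. All real places of $k(\sqrt a)\subseteq\Ra$ lie over $v_0$, so the corresponding transition map in \eqref{eq:colim} has rank one in degree $n$. Thus $\dim A_n\leq1$. The classes $e_{v_0}$ are compatible and define a non-zero functional, so $A_n\cong\Q$.

Now let $X=E$ and $n\geq1$, so that $G_n=F^n\rtimes\Or_n(F)$. Consider the Hochschild--Serre spectral sequence
\[
E^2_{a,b}=H_a(\Or_n(F);\Lambda^b_\Q F^n\otimes\Q^t)\Rightarrow H_{a+b}(G_n;\Q^t).
\]
The row $b=0$ splits off, and the other rows converge to the groups $A_{n,j}$. It suffices to show that $E^2_{0,n}\cong F$ via the determinant, and that all other terms with $b\geq1$ and $a+b\leq n+1$ vanish. For $n=1$ this is clear, because only $a=0$ and odd $b$ contribute.

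Let $n\geq2$ and let $k\subseteq F$ be a number field. Put $\Gamma_k=\Spin_n(k)$ for $n\geq3$ and $\Gamma_k=\SO_2(k)$ for $n=2$. With $\sigma$ running through the embeddings of $k$ into $\C$, we have
\[
(\Lambda^b_\Q k^n)\otimes\C=\bigoplus_{\sum b_\sigma=b}\ \bigotimes_\sigma\Lambda_\C^{b_\sigma}\C^n.
\]
The trivial constituents for $\prod_\sigma\SO_n(\C)$ are exactly the summands in which every $b_\sigma$ is $0$ or $n$. All other constituents have vanishing $\Gamma_k$-homology. For $n\geq3$ this is Theorem~\ref{thm:BY}~b), since a sum of squares is anisotropic over $k\subseteq\R$. For $n=2$ they are non-trivial characters of the abelian group $\Gamma_k$, which is Zariski dense in the product.

Hence $H_*(\Gamma_k;\Lambda^b_\Q k^n)=0$ unless $n$ divides $b$. For $b=n$ the trivial part has dimension $[k:\Q]$, so the determinant maps it isomorphically onto $k$. Passing to the limit over $k$, we find that among the rows $1\leq b\leq n+1$ only $b=n$ is non-zero, and that
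\[
E^2_{a,n}=H_a(\Or_n(F))\otimes F.
\]
Finally $H_1(\Or_n(F))=0$, because this group is generated by involutions.
\end{proof}

\section{The structure of the scissors congruence groups}\label{sec:structure}

The inclusion of the last term $L^n\cong\Q^t$ into the resolution $L^\bullet$ induces a map $H_n(G_n;\Q^t)\to\cP_F(X^n)$. We denote its restriction to $A_n$ by $\iota_n$. Recall that we assume $n\geq1$ if $X=E$.

\begin{theorem}\label{thm:structure}
In all three geometries, $H_1(G_n;\St(X^n))=0$ and $\iota_n\colon A_n\to\cP_F(X^n)$ is injective. For any choice of linear retractions $\pi_p\colon\cP_F(X^p)\to A_p$, the maps
\begin{equation}\label{eq:cofree}
\big((\pi_p\otimes\id)\Delta_{n-p}\big)_p\colon\cP_F(X^n)\to\bigoplus_{p\leq n}A_p\otimes\cS_{n-p}
\end{equation}
form an isomorphism from $\cP_F(X)$ to the cofree $\cS$-comodule on $\bigoplus_pA_p$. The image of $\iota_n$ is the joint kernel of the $\Delta_k$ with $k\geq1$.
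\end{theorem}

\begin{proof}
Put $\cS_{k,b}=H_b(\Or_k(F);\St(F^k))$. We use induction on $n$, for the three geometries together. Since $\cS_{k,1}$ is the first homology group belonging to $S^{k-1}$, we may assume that
\begin{equation}\label{eq:induction}
\cS_{k,1}=0\qquad\text{for }k\leq n.
\end{equation}

Let $T^p$ be the total complex of the bar complex of $G_n$ with coefficients in $L^p\to\dots\to L^n$. A bar chain of degree $d$ with coefficients in $L^j$ is placed in degree $d-j$. By Proposition~\ref{prop:resolution}~a),
\begin{equation}\label{eq:T0}
H_j(T^0)=H_j(G_n;\St(X^n)).
\end{equation}
For $X=S,H$, formula \eqref{eq:Lp}, Shapiro's lemma and the K\"unneth formula give
\begin{equation}\label{eq:gr}
H_j(T^p/T^{p+1})=\bigoplus_{a+b=j}A_{p,a}\otimes\cS_{n-p,b}.
\end{equation}

For $X=E$ we modify $T^p$ as follows. Let
\[
\bar L^p=\bigoplus_{U}\ori(U)\otimes\St(F^n/U),
\]
where $U$ runs through the $p$-dimensional linear subspaces of $F^n$. The complex $\bar L^\bullet$ is the whole exact sequence of Proposition~\ref{prop:resolution}~a) for $S^{n-1}$. Taking directions of flats and linear parts of isometries gives a surjection from $T^p$ onto the corresponding complex for $\Or_n(F)$ and $\bar L^{\geq p}$. We replace $T^p$ by its kernel. Then \eqref{eq:T0} remains true, because $\bar L^\bullet$ is exact. On the homology of the $p$-th quotient, the surjection induces the split surjection $H_*(G_p;\Q^t)\to H_*(\Or_p(F);\Q^t)$, tensored with $\cS_{n-p,*}$. So \eqref{eq:gr} now holds for $X=E$ as well.

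By Theorem~\ref{thm:gap} and \eqref{eq:induction}, the group \eqref{eq:gr} vanishes for $j=\pm1$ and equals $A_p\otimes\cS_{n-p}$ for $j=0$. Descending induction on $p$ gives $H_{\pm1}(T^p)=0$ and short exact sequences
\begin{equation}\label{eq:ses}
0\to H_0(T^{p+1})\to H_0(T^p)\xrightarrow{\ \rho_p\ }A_p\otimes\cS_{n-p}\to0.
\end{equation}
This proves $H_1(G_n;\St(X^n))=0$. It also shows that the spaces $\Phi^p=H_0(T^p)$ form a decreasing filtration of $\cP_F(X^n)$ with $\Phi^n=A_n$. In particular, $\iota_n$ is injective.

We next compare this filtration with the Dehn invariants. Write $\HH$ for hyperhomology. By Proposition~\ref{prop:resolution}~b) we have a commuting diagram
\[
\begin{CD}
\HH_0(G_n;L^{\geq p}) @>{c}>> \HH_0(G_n;N^{\geq p})=H_p(G_n;L^p)\\
@VVV @VVV\\
\cP_F(X^n) @>{\Delta_{n-p}}>> \HH_0(G_n;N^\bullet)=\cP_F(X^p)\otimes\cS_{n-p}.
\end{CD}
\]
The composite of $H_0(T^p)\to\HH_0(G_n;L^{\geq p})$ with the top map is $\rho_p$. By Shapiro's lemma and the K\"unneth formula, the right-hand map is $\iota_p\otimes\id$ on the summand $A_p\otimes\cS_{n-p}$. Thus
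\[
\Delta_{n-p}|_{\Phi^p}=(\iota_p\otimes\id)\circ\rho_p.
\]
So the $p$-th component of \eqref{eq:cofree} vanishes on $\Phi^{p+1}$ and maps $\Phi^p/\Phi^{p+1}$ isomorphically onto $A_p\otimes\cS_{n-p}$. Hence \eqref{eq:cofree} is triangular with invertible diagonal, and therefore bijective. It is a map of comodules by coassociativity. The same formula shows that the joint kernel of the $\Delta_k$ with $k\geq1$ is $\Phi^n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $F=\Ra$. The cobar complex of a cofree comodule $A\otimes\cS$ has cohomology $A$ at its first term and is exact elsewhere, a contraction being given by the counit. Now apply Theorems~\ref{thm:structure} and~\ref{thm:gap}.
\end{proof}

Let $\delta_j\colon\cS_{2j}\to\cS_2^{\otimes j}$ be the iterated coproduct.

\begin{corollary}\label{cor:S}
There are isomorphisms
\[
\cS_{2j}(F)\cong\bigoplus_{\substack{m_1+\dots+m_s=j\\ m_1,\dots,m_s\geq1}}\ \bigotimes_{l=1}^sK_{2m_l-1}(F(i))^{(-1)^{m_l}}.
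\]
For $F=\Rt$ every $\delta_j$ is an isomorphism. For $F=\Ra$ the kernel of $\delta_2$ is $K_3(\Qb)^+\neq0$.
\end{corollary}

\begin{proof}
The formula follows by iterating \eqref{eq:cofree} for $X=S$.

A totally real field has no complex place. So for $F=\Rt$, Remark~\ref{rem:duals} gives $A_p(S)=0$ for all $p\neq1$. Then $A_1=\cS_2$, and \eqref{eq:cofree} says that $\cS_{2j}\to\cS_2\otimes\cS_{2j-2}$ is bijective for $j\geq1$.

For $F=\Ra$ we have $\ker\delta_2=A_3(S)$, since $\cS_1=\cS_3=0$. This group contains $K_3(k)\otimes\Q$ for every real number field $k$, and the latter is non-zero for $k=\Q(\sqrt[3]2)$.
\end{proof}

\section{Euclidean polytopes}\label{sec:euclid}

In the Euclidean case the volume provides the retractions required in Theorem~\ref{thm:structure}.

\begin{lemma}\label{lem:volume}
For $n\geq1$ the map $\vol\circ\,\iota_n\colon A_n(E)\to F$ is an isomorphism.
\end{lemma}

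\begin{proof}
Fix an orientation, and let $\phi\colon\Lambda^n_\Q F^n\to F$ be the composite of $\vol\circ\,\iota_n$ with the surjection from Theorem~\ref{thm:gap}. It factors as
\[
H_n(F^n;L^n)\to H_0(F^n;\St(E^n))\xrightarrow{\ \vol\ }F.
\]
The resolution $L^\bullet$ is equivariant for the whole affine group. An element $g\in\GL_n(F)$ acts on $L^n$ by the sign of $\det g$ and on volumes by $|\det g|$. Therefore $\phi(gv_1\wedge\dots\wedge gv_n)=\det(g)\,\phi(v_1\wedge\dots\wedge v_n)$. So there is $\gamma\in F$ with $\phi=\gamma\cdot\det$ on all $F$-bases.

The $F$-bases span $\Lambda^n_\Q F^n$: write $v_i=(v_i+tu_i)-tu_i$, with a fixed basis $(u_i)$ and a large integer $t$, and expand. Thus $\phi=\gamma\cdot\det$ everywhere. By Theorem~\ref{thm:gap} it remains to see that $\gamma\neq0$.

The angles of the unit cube at its proper faces are orthants. Two adjacent orthants form a suspension, so these angles vanish in $\cS_k$. By Theorem~\ref{thm:structure} the cube lies in the image of $\iota_n$, and its volume is non-zero.
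\end{proof}

\begin{theorem}\label{thm:Euclid}
For every Pythagorean field $F\subseteq\Ra$ and every $n\geq1$, the Dehn invariants give an isomorphism
\[
(D_{2j})_j\colon\cP_F(E^n)\xrightarrow{\ \cong\ }\bigoplus_{0\leq2j<n}F\otimes\cS_{2j}(F).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:structure} with $\pi_p=(\vol\circ\,\iota_p)^{-1}\circ\vol$, and recall that $\cS_k=0$ for odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The conditions in a) and b) are necessary, because $D_k$ and $h_j$ are defined on $\cP_\R(E^n)$.

a) Take $F=\Ra$. By Lemma~\ref{lem:Tarski}, $F\otimes\cS_k(F)$ embeds into $\R\otimes\cS_k(\R)$. So if the invariants \eqref{eq:Dehn} agree, then Theorem~\ref{thm:Euclid} gives $[P]=[Q]$ in $\cP_F(E^n)$, and hence in $\cP_\R(E^n)$. Now apply Remark~\ref{rem:Zylev}.

b) The invariant $h_j$ is obtained by applying $\Delta_2$ a total of $j$ times and then taking the volume. By coassociativity,
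\begin{equation}\label{eq:hD}
h_j=(\id\otimes\delta_j)\circ D_{2j}.
\end{equation}
Take $F=\Rt$. By Remark~\ref{rem:S2}, Corollary~\ref{cor:S} and Theorem~\ref{thm:Euclid}, the invariants \eqref{eq:Hadwiger} are jointly injective on $\cP_F(E^n)$. We conclude as in a).

c) Take $F=\Ra$ and $0\neq\xi\in\ker\delta_2$. Since $n\geq5$, Theorem~\ref{thm:Euclid} provides $x\in\cP_F(E^n)$ with $D_4(x)=1\otimes\xi$ and $D_k(x)=0$ for $k\neq4$. By \eqref{eq:hD}, all $h_j(x)$ vanish. After multiplying by a positive integer we can write $x=[P']-[Q']$ with algebraic polytopes $P'$ and $Q'$. Choose an algebraic cube $C$ containing $Q'$, and translate $P'$ away from $C$. Then $P=P'\cup\overline{C\setminus Q'}$ satisfies $[P]-[C]=x$. So $P$ and $C$ have the same invariants $h_j$, including the volume. They are not scissors congruent, because $x\neq0$ in $\cP_\R(E^n)$ by Lemma~\ref{lem:Tarski}.
\end{proof}

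\section{Examples and applications}\label{sec:examples}

\begin{example}[$n\leq6$]
Put $T=\cS_2(F)\subseteq\R/\pi\Q$. For $n=3,4$, Theorem~\ref{thm:Euclid} reads $\cP_F(E^n)\cong F\oplus(F\otimes T)$. This agrees with the theorems of Sydler and Jessen, as the cokernel $\Omega^1_{F/\Q}$ of Dehn's invariant vanishes for algebraic $F$. For $n=5,6$ we get
\[
\cP_F(E^n)\cong F\otimes\big(\Q\oplus T\oplus T^{\otimes2}\oplus K_3(F)_\Q\big).
\]
The invariants $h_0,h_1,h_2$ detect the first three summands. The last summand is their joint kernel, and it vanishes precisely when $F$ is totally real.
\end{example}

Theorem A only needs the directions of the facets to be algebraic.

\begin{proposition}
Parts a) and b) of Theorem A hold for all finite unions of convex polytopes in $\R^n$ whose facets have normal vectors in $F^n$, where $F=\Ra$ in a) and $F=\Rt$ in b).
\end{proposition}

\begin{proof}
We use McMullen's structure theorem \cite{McM} for the polytope algebra $\bigoplus_{d\geq0}\Xi_d$, whose product is the Minkowski sum. It says that $\Xi_+=\bigoplus_{d\geq1}\Xi_d$ is a graded real algebra, that the dilation by $t>0$ acts on $\Xi_d$ as $t^d$, and that $\log[P]\in\Xi_1$ for convex $P$.

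The space $\cP_\R(E^n)$ is the quotient of $\Xi_+$ by a dilation-invariant $\Q$-subspace, so it inherits the grading and the real structure. The invariants $D_k$ and $h_j$ are homogeneous under dilations, hence $\R$-linear. The image $M$ of $\cP_F(E^n)$ is stable under dilations by $F_{>0}$, hence an $F$-subspace. By the proof of Theorem~A, the relevant invariants map $M$ injectively into $F\otimes Y\subseteq\R\otimes Y$, where $Y=\bigoplus\cS_k(\R)$ in a) and $Y=\bigoplus(\R/\pi\Q)^{\otimes j}$ in b). Extending scalars from $F$ to $\R$ shows that they are injective on the real span of $M$.

Let $P$ be convex with normal vectors in $F^n$. The support vectors of the polytopes whose normal fan coarsens that of $P$ form a polyhedral cone defined over $F$. So $P$ is a Minkowski sum $\sum t_iP_i$, with real $t_i\geq0$ and polytopes $P_i$ with vertices in $F^n$. Each $\log[P_i]$ is a rational polynomial in $[P_i]$. Hence the class of $[P]=\exp(\sum t_i\log[P_i])$ lies in the real span of $M$. A finite union of such polytopes is cut into convex pieces of the same kind by its facet hyperplanes.
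\end{proof}

Lagarias and Moews \cite{LM} showed that the classical Dehn invariants of a space-filling polytope vanish, and deduced the next statement for $n\leq4$, without any assumption on the vertices. Their counting argument also applies to the invariants $D_k$.

\begin{corollary}
If a polytope $P\subseteq\R^n$ with algebraic vertices tiles $\R^n$ by congruent copies, then it is scissors congruent to a cube.
\end{corollary}

\begin{proof}
By Theorem A it suffices to show that $d:=(\id\otimes\lambda)D_k(P)$ vanishes for every $0<k<n$ and every linear form $\lambda\colon\cS_k(\R)\to\Q$. Triangulate $P$, and thereby all tiles. Let $N_R$ be the number of tiles meeting the ball $B$ of radius $R$. Then
\[
N_R\,d=\sum_{\sigma,f}\vol(f\cap B)\,\lambda(\angle(f,\sigma))+\sum_{\sigma,f}\vol(f\setminus B)\,\lambda(\angle(f,\sigma)),
\]
where $\sigma$ runs through the simplices of these tiles and $f$ through their faces of codimension $k$. Only tiles meeting $\partial B$ contribute to the second sum, so it is $O(R^{n-1})$.

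For the first sum, fix an affine subspace $U$ of codimension $k$ and a generic point $x\in U\cap B$. The tangent cones at $x$ of the simplices containing $x$ are invariant under translations along $U$. Their images tile the normal space, whose class in $\cS_k(\R)$ is zero. Each image either is an angle $\angle(f,\sigma)$ with $x\in f\subseteq U$, or contains a line and has class zero. Integrating over $x$ and summing over $U$ shows that the first sum vanishes. Since $N_R$ grows like $R^n$, we get $d=0$.
\end{proof}

We close with an algorithmic consequence, which was known for $n\leq4$ \cite{Kr}.

\begin{corollary}
There is an algorithm that decides whether two polytopes in $\R^n$ with algebraic vertices are scissors congruent.
\end{corollary}

\begin{proof}
Let $F=\Ra$. By Theorem A it suffices to compute the $\Q$-linear relations among finitely many given elements of $\cS_{2m}$. We use induction on $m$. For $m=1$ these are multiplicative relations among algebraic numbers, which are computable \cite{Ma}.

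Let $m\geq2$. By induction we can compute which combinations have vanishing Dehn invariants. So we may assume that the given elements $x_1,\dots,x_l$ lie in $A_{2m-1}(S)$. The complex $T^0$ from Section~\ref{sec:structure} is countable and has a computable differential. An exhaustive search therefore finds a number field $k$ and cycles $z_i$ of $\Spin_{2m}(k)$ that represent the $x_i$. By Lemma~\ref{lem:K}, the map $H_{2m-1}(\Spin_{2m}(k))^-\to A_{2m-1}(S)$ is injective. So the dimension of the span of the $x_i$ is the rank of the real matrix $(\langle e_v,z_i\rangle)_{v,i}$.

By the explicit van Est isomorphism \cite{Du76}, the entries of this matrix are sums of integrals of invariant forms over geodesic simplices. They can thus be computed to any precision. We now search in parallel for non-vanishing minors and for relations among the $x_i$, the latter by enumerating boundaries in $T^0$. Eventually the size of a non-vanishing minor and the dimension of the space of relations found add up to $l$. At that point all relations are known.
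\end{proof}

\end{document}
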